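\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Numerical Dimension and the Second Chern Class of Calabi--Yau Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Calabi--Yau $n$-fold of Picard number one or, more generally, one on which every non-trivial pseudoeffective Cartier divisor is big. We prove that for every nef class $\alpha$ the numbers $c_2(X)\cdot\alpha^{n-2}$ and $(\alpha^n)^{(n-2)/n}$ agree up to a factor depending only on $n$. On an arbitrary Calabi--Yau manifold the same estimate holds unless some pseudoeffective divisor has small degree. It follows that in Picard number one a bound for $c_2(X)\cdot H^{n-2}$ alone leaves only finitely many deformation families. It also follows that nef real classes on the manifolds above have numerical dimension $0$, $n/2$ or $n$.
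\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

\noindent The numerical dimension of a pseudoeffective divisor $D$ measures how fast $D+tA$ loses positivity as $t\downarrow0$, where $A$ is ample. Lehmann \cite{Leh13} and Eckl \cite{Eck16} compared its many definitions, and Eckl used the comparison to reformulate the Abundance Conjecture. For nef $D$ the principal definitions all give $\nu(D)=\max\{k\mid D^k\not\equiv0\}$. For other classes they can differ, as Lesieutre \cite{Les22} showed with an $\mathbb R$-divisor on a Calabi--Yau threefold. Proofs of abundance, and of the semi-ampleness of nef Cartier divisors on Calabi--Yau manifolds, have now been given in \cite{Ope26a,Ope26b}. These results do not cover real classes. To control a real class one needs estimates that are uniform on the whole ample cone.

\noindent On a hyperk\"ahler manifold of dimension $n$, Fujiki's relations \cite{Fuj87} provide such an estimate: $c_2\cdot\alpha^{n-2}$ is a constant multiple of $(\alpha^n)^{(n-2)/n}$. We show that this relation persists for holonomy $SU(n)$, up to a factor depending only on the dimension.

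\noindent A \emph{Calabi--Yau manifold} is a simply connected complex projective manifold $X$ of dimension $n\geq3$ with trivial canonical bundle and $H^0(X,\Omega_X^p)=0$ for $0<p<n$. We consider the condition
\begin{itemize}
\item[(B)] every numerically non-trivial pseudoeffective Cartier divisor on $X$ is big.
\end{itemize}
It holds if $X$ has Picard number one. It also holds for the threefold used in \cite{Les22}.

\begin{thm}\label{main-thm}
For every $n\geq3$ there is a constant $C_n$ such that, for every Calabi--Yau $n$-fold $X$ satisfying \textup{(B)} and every nef class $\alpha\in N^1(X)_{\mathbb R}$,
\[ C_n^{-1}\,(\alpha^n)^{\frac{n-2}{n}}\;\leq\; c_2(X)\cdot\alpha^{n-2}\;\leq\; C_n\,(\alpha^n)^{\frac{n-2}{n}}. \]
\end{thm}

\noindent For threefolds of Picard number one this reads $c_2\cdot H\asymp(H^3)^{1/3}$. As an illustration, $(H^3,c_2\cdot H)$ equals $(2,44)$ for the double octic, $(5,50)$ for the quintic, $(16,64)$ for the intersection of four quadrics and $(42,84)$ for the linear section of $Gr(2,7)$. In all four cases the ratio lies between $24$ and $35$.

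\noindent Some hypothesis is needed. On a threefold, an elliptic fibration given by a class $D$ with $c_2\cdot D>0$ violates the upper bound, and a fibration in abelian surfaces violates the lower bound. To say what happens in general we use the following invariants.

\begin{Def}\label{inv-def}
Let $\alpha$ be an ample $\mathbb R$-class on a Calabi--Yau $n$-fold $X$.
\begin{enumerate}
\item $\delta(\alpha):=c_2(X)\cdot\alpha^{n-2}/\alpha^n$.
\item $\lambda(\alpha):=\inf N\cdot\alpha^{n-1}/\alpha^n$, where $N$ ranges over the numerically non-trivial pseudoeffective Cartier divisors.
\item $\epsilon_1(\alpha)\geq\dots\geq\epsilon_n(\alpha)$ are the successive minima at a very general point \textup{(}see \ref{eps-ssec}\textup{)}.
\item $\sigma(\alpha)$ is the infimum of those $s$ for which $\Omega_X\langle s\alpha\rangle$ is nef on all curves not contained in some proper closed subset of $X$.
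\end{enumerate}
\end{Def}

\begin{thm}\label{gen-thm}
Let $X$ be any Calabi--Yau $n$-fold and $\alpha$ an ample $\mathbb R$-class with $\alpha^n=1$.
\begin{enumerate}
\item For every $\lambda_0>0$ there is $c(n,\lambda_0)>0$ such that $\lambda(\alpha)\geq\lambda_0$ implies $\delta(\alpha)\geq c(n,\lambda_0)$.
\item There is $C(n)$ such that $\lambda(\alpha)\geq C(n)$ implies $\delta(\alpha)\leq C(n)$.
\end{enumerate}
\end{thm}

\noindent For $\alpha^n=1$ the proof passes through the inequalities
\[ \epsilon_1\leq C\max\{1,1/\lambda\},\qquad \sigma\leq C\big(\sqrt\delta+\delta/\lambda\big), \]
which are proven in Section~\ref{ineq-sec} together with part (2). Part (1) is the main point and occupies Section~\ref{gap-sec}. If $\delta$ were very small, twisted symmetric differentials would be plentiful. We then form a Wronskian on the projectivized tangent bundle of $X\times X$ and show that it vanishes too much along the diagonal.

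\noindent In Section~\ref{appl-sec} we deduce Theorem~\ref{main-thm} and its consequences for the numerical dimension and for boundedness:

\begin{cor}[\textbf{$=$ Corollary~\ref{nd-cor}}]
If $X$ satisfies \textup{(B)}, every nef $\mathbb R$-divisor on $X$ has numerical dimension $0$, $n/2$ or $n$. If moreover $n$ is odd, every nef $\mathbb R$-divisor is semi-ample.
\end{cor}

\begin{cor}[\textbf{$=$ Corollary~\ref{bdd-cor}}]
Fix $n$ and $M$. The Calabi--Yau $n$-folds that satisfy \textup{(B)} and carry an ample Cartier divisor $H$ with $c_2(X)\cdot H^{n-2}\leq M$ form finitely many deformation families.
\end{cor}

\noindent Thus Calabi--Yau $n$-folds of Picard number one are bounded if and only if one Chern number of the ample generator is bounded. We do not prove that it is. For the boundedness problem on threefolds see Wilson \cite{Wil21}.

\noindent The positivity of $c_2\cdot\alpha^{n-2}$ for ample $\alpha$ is due to Yau \cite{Yau78}. Its vanishing on the boundary of the ample cone was studied by Shepherd-Barron and Wilson \cite{SBW94}. To our knowledge no lower bound growing with the degree was known, even for threefolds, and the known algebraic upper bounds are linear in the degree (see \cite{KW14}). Up to a dimensional factor, $\delta(\alpha)$ is the mean square curvature of the Ricci-flat metric in $\alpha$. Under a diameter bound, an upper bound for it therefore follows from the work of Jiang and Naber \cite{JN21}. Our estimates need no such bound.

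\noindent Two ideas are borrowed. The first is that a gap between local positivity and volume produces a fibration; it goes back to \cite{EKL95,HK03,Nak05} and we use it in the form of Ambro and Ito \cite{AI20}. The second is to make a determinant vanish along the diagonal of a square. It comes from the proof of non-vanishing in \cite{Ope26a}, and Cao and P\u aun \cite{CP26} recast it in terms of Wronskians. There it is applied to a $\mathbb P^1$-bundle built from the canonical bundle. Here it is applied to the tangent bundle, and the exceptional cases are excluded by holonomy.

\section{Invariants of an ample class}\label{inv-sec}

\noindent From now on $X$ is a Calabi--Yau $n$-fold. Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $n$ and may change from line to line. We write $\mathbb P(\Omega_Y)$ for the variety of lines in $T_Y$, $\pi$ for its projection to $Y$ and $\xi$ for the tautological class, so that $\pi_*\cO(k\xi)=S^k\Omega_Y$. We put $W:=\mathbb P(\Omega_X)$.

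\subsection{$\delta(\alpha)$}\label{delta-ssec}
The Ricci-flat metrics on $X$ have holonomy $SU(n)$ \cite{Yau78,Bea83}. Hence $\delta(\alpha)>0$. By a \emph{tensor bundle} we mean a direct summand of a finite sum of tensor powers of $\Omega_X$. Since $T_X\cong\Omega_X^{n-1}$, all Schur powers of $T_X$ are tensor bundles. Tensor bundles are semistable of slope zero. By the Bochner principle, holomorphic tensors on $X$ and on $X\times X$ are parallel.

\noindent The invariants of Definition~\ref{inv-def} are homogeneous in $\alpha$, and $\delta$ and $\lambda$ are continuous. We may therefore assume that $\alpha$ is a positive real multiple of a very ample divisor $H$. Let
\[ X=X_n\supset X_{n-1}\supset\dots\supset X_2\supset X_1 \]
be a general flag cut out by members of $|H|$. After replacing $H$ by a multiple, $\Omega_X|_{X_1}$ is semistable \cite{MR82}. The same then holds for every tensor bundle.

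\subsection{$\lambda(\alpha)$}
By Campana and P\u aun \cite{CP19}, torsion-free quotients of $\Omega_X^{\otimes k}$ have pseudoeffective determinant. As $K_X=0$, this gives for every tensor bundle $V$ and line bundle $N$:
\begin{equation}\label{CP-eq}
H^0(X,V\otimes N)\neq0\quad\Longrightarrow\quad N\text{ is pseudoeffective}.
\end{equation}
Numerically trivial line bundles on $X$ are trivial, because $X$ is simply connected.

\subsection{$\epsilon_i(L)$}\label{eps-ssec}
Let $L$ be a big $\mathbb Q$-divisor on a smooth projective variety $Z$ of dimension $d$, and let $z\in Z$ be very general. Let $B_z(\tau)$ be the intersection of the supports of all effective $\Delta\sim_{\mathbb Q}L$ with $\mult_z\Delta>\tau$. The \emph{successive minima} $\epsilon_1\geq\dots\geq\epsilon_d>0$ of \cite{AI20} are characterized by
\[ \operatorname{codim}_zB_z(\tau)=p\iff\epsilon_{p+1}\leq\tau<\epsilon_p\qquad(\epsilon_0=\infty,\ \epsilon_{d+1}=0). \]
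So $\epsilon_1$ is the supremum of the multiplicities $\mult_z\Delta$. For ample $L$, $\epsilon_d$ is the Seshadri constant. Ambro and Ito prove
\begin{equation}\label{AI-eq}
\epsilon_1\cdots\epsilon_d\leq\vol(L)\leq d!\,\epsilon_1\cdots\epsilon_d.
\end{equation}
We also use the differentiation lemma (\cite[Prop.2.3]{EKL95}, \cite{Nak05}, \cite[\S3]{AI20}). If $F$ is an irreducible component of $B_z(\tau)$ through $z$, then every effective $\Delta\sim_{\mathbb Q}L$ satisfies
\begin{equation}\label{diff-eq}
\mult_F\Delta\geq\mult_z\Delta-\tau.
\end{equation}

\subsection{$\sigma(\alpha)$}
This invariant lets us pass from tensor-valued sections to divisors.

\begin{lem}\label{scalar-lem}
Let $g:Y\to X$ be a surjective morphism from a smooth projective variety and $M$ a line bundle on $Y$. If $g^*\Omega_X^{\otimes k}\otimes M$ has a non-zero section, then $M+kn\sigma(\alpha)g^*\alpha$ is pseudoeffective.
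\end{lem}

\begin{proof}
Let $s>\sigma(\alpha)$, and let $\Gamma$ be the normalization of a general member of a covering family of curves on $Y$. The bundle $g^*\Omega_X|_\Gamma$ has degree zero and minimal slope at least $-s\,g^*\alpha\cdot\Gamma$. So its maximal slope is at most $ns\,g^*\alpha\cdot\Gamma$. The section does not vanish on $\Gamma$, hence $(M+kns\,g^*\alpha)\cdot\Gamma\geq0$. We conclude by the duality theorem of \cite{BDPP13}.
\end{proof}

\noindent If $\Omega_X\langle M\rangle$ is nef on a smooth surface $S\subset X$, its second Segre number is non-negative. This reads
\begin{equation}\label{segre-eq}
c_2(X)\cdot S\leq\tbinom{n+1}{2}\,M^2\cdot S.
\end{equation}

\section{Inequalities between the invariants}\label{ineq-sec}

\subsection{$\epsilon_1\leq C\max\{1,1/\lambda\}$}
The following proposition will be applied to $X$ and to two projective bundles. We use slopes with respect to a movable curve class. For these, Harder--Narasimhan filtrations exist and maximal slopes add under tensor products \cite{GKP16}.

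\begin{prop}\label{fib-prop}
For every $d$ there is a constant $C_d$ with the following property. Let $L$ be a big $\mathbb Q$-divisor on a smooth projective variety $Z$ of dimension $d$. Let $\Gamma$ be a non-zero movable curve class such that every subsheaf of $\Omega_Z$ has $\Gamma$-degree $\leq0$. Suppose that $\epsilon_1(L)>C_d\vol(L)^{1/d}$. Then there is a dominant rational map $f:Z\dashrightarrow Z'$ with $0<\dim Z'<d$ and irreducible general fibres such that:
\begin{enumerate}
\item the saturation $\cN\subset\Omega_Z$ of $f^*\Omega_{Z'}$ satisfies $-c_1(\cN)\cdot\Gamma\leq C_d\,L\cdot\Gamma/\epsilon_1(L)$;
\item for a very general fibre $F$ there is an effective $\Delta\sim_{\mathbb Q}L$ with $\mult_F\Delta\geq\epsilon_1(L)/4$.
\end{enumerate}
\end{prop}

\begin{proof}
Define $M_1=1$ and recursively
\[ \theta_p=\frac1{4\,d!\,M_p^p},\qquad\Lambda_p=\frac{4d}{\theta_p},\qquad M_{p+1}=M_p\Lambda_p. \]
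By \eqref{AI-eq} we have $\epsilon_d\leq\vol(L)^{1/d}$. So if $C_d\geq M_d$, there is a first index $p<d$ with $\epsilon_p>\Lambda_p\epsilon_{p+1}$. Then $\epsilon_1\leq M_p\epsilon_p$. Put $\tau=\epsilon_{p+1}$.

\smallskip
\noindent\emph{The fibration.} Let $F$ be a component of $B_z(\tau)$ of codimension $p$ through $z$. As $3\tau<\epsilon_p$, it is also a component of $B_z(3\tau)$. Let $y$ be a very general point of $F$; it is very general in $Z$ as well. By \eqref{diff-eq}, a divisor of multiplicity $>3\tau$ at $z$ has multiplicity $>\tau$ at $y$. Hence $B_y(\tau)\subset B_z(3\tau)$. Since $B_y(\tau)$ has codimension $p$ at $y$, it coincides with $F$ near $y$.

For very general $y\in Z$ the sets $B_y(\tau)$ are the fibres of one closed subset of $Z\times Z$. So for every very general $y$ there is exactly one component $F_y$ through $y$, and $F_y=F_z$ for very general $y\in F_z$. Thus $y\mapsto F_y$ is a rational map to the Chow variety with general fibres $F_y$. This is $f$. Part (2) follows from \eqref{diff-eq}, applied to a divisor of multiplicity $>\epsilon_1/2$ at $z$.

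\smallskip
\noindent\emph{A degree count.} For (1) we may assume $c_1(\cN)\cdot\Gamma<0$. Let $\mathcal Q=\cN/\mathcal G$ be the last Harder--Narasimhan quotient of $\cN$, of slope $-\mu<0$, and put $\mathcal R=\Omega_Z/\cN$. Then $-c_1(\cN)\cdot\Gamma\leq d\mu$. The hypothesis on $\Gamma$ gives $\mu_{\max}(\mathcal G)\leq0$ and $\mu_{\max}(\mathcal R)\leq d\mu$.

Let $m$ be large and divisible. Filter the trivial bundle $H^0(Z,mL)\otimes\cO_Z$ by the kernels of the jet maps. The graded pieces inject into $S^k\Omega_Z(mL)$. Refine the filtration using $\mathcal G\subset\cN\subset\Omega_Z$. Outside codimension two we obtain graded pieces
\[ \cW_{l,j,i}\subset S^l\mathcal R\otimes S^j\mathcal Q\otimes S^i\mathcal G\otimes\cO(mL). \]
Their degrees add up to zero, so
\begin{equation}\label{deg-eq}
0\leq\sum\rk\cW_{l,j,i}\cdot\big(m\,L\cdot\Gamma+(dl-j)\mu\big).
\end{equation}

The ranks count monomials. Choose a basis of $\Omega_{Z,z}$ adapted to $\mathcal G\subset\cN$, whose members $y_1,\dots,y_{d-p}$ outside $\cN$ restrict to general coordinates on $T_zF$. Attach to each section an initial monomial of its leading form at $z$, as follows. Maximize first the degree $l$ in the $y$-variables, then the degree $j$ in the $\mathcal Q$-variables, and then use a lexicographic order beginning with $y_{d-p}>\dots>y_1$. There are $h^0(mL)$ initial monomials, and $\rk\cW_{l,j,i}$ of them have multidegree $(l,j,i)$.

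\smallskip
\noindent\emph{Bounds for the monomials.} Each initial monomial has degree $k\leq m\epsilon_1$. Fix $q>p$. The set $B_z(\epsilon_q)$ has a component through $z$ of dimension $e\geq d-q+1$, and this component lies in $F$. By \eqref{diff-eq}, a leading form of degree $k$ vanishes to order at least $k-m\epsilon_q$ along its tangent cone.

A one-parameter group of diagonal matrices degenerates the leading form to its initial monomial. The tangent cone lies in $T_zF$ and is finite over the coordinates $y_1,\dots,y_e$. So it degenerates to the coordinate subspace on which only these are non-zero. By semicontinuity of multiplicities, the initial monomial has degree at most $m\epsilon_q$ in $y_1,\dots,y_e$.

In particular $l\leq m\tau\leq\theta_pm\epsilon_1/(4d)$. Also, by \eqref{AI-eq}, the number of initial monomials with $j\leq\theta_pm\epsilon_1$ is at most
\[ (\theta_p+o(1))\,m^d\epsilon_1^p\,\epsilon_{p+1}\cdots\epsilon_d\leq(\theta_pM_p^p+o(1))\,m^d\vol(L)\leq\tfrac12h^0(mL). \]
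Hence the average of $j-dl$ is at least $\theta_pm\epsilon_1/4$. Now \eqref{deg-eq} gives $\mu\leq4L\cdot\Gamma/(\theta_p\epsilon_1)$, which proves (1).
\end{proof}

\begin{cor}\label{width-cor}
If $\alpha^n=1$, then $\epsilon_1(\alpha)\leq C\max\{1,1/\lambda(\alpha)\}$.
\end{cor}

\begin{proof}
Suppose $\epsilon_1(\alpha)$ exceeds the constant of Proposition~\ref{fib-prop}, and apply that proposition with $Z=X$ and $\Gamma=\alpha^{n-1}$. The class $N=-c_1(\cN)$ is pseudoeffective by \eqref{CP-eq}. It is non-zero because $X$ has no holomorphic $p$-forms for $0<p<n$. Hence $\lambda(\alpha)\leq N\cdot\alpha^{n-1}\leq C/\epsilon_1(\alpha)$.
\end{proof}

\subsection{$\sigma\leq C(\sqrt\delta+\delta/\lambda)$}
In this subsection $\delta$ and $\lambda$ are those of $H$, and $V(J)$ means $V\otimes\cO(JH)$. Put
\[ R_k=\rk S^k\Omega_X,\qquad P(J)=H^n\tbinom{J+n-1}{n}+\tbinom{J+n-1}{n-1}. \]
For $k,J\geq1$, consider the closed set of points of $W$ at which every section of $k\xi+JH$ has multiplicity at least $k/(8n)$. Let $\Theta(k,J)\subset X$ be its image.

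\begin{lem}\label{curve-lem}
The twisted bundle $\Omega_X\langle\frac{2J}kH\rangle$ is nef on every curve not contained in $\Theta(k,J)$.
\end{lem}

\begin{proof}
Let $s\geq0$ be the least number such that $\Omega_X\langle sH\rangle$ is nef on the curve. Let $\Gamma$ be the normalization of a curve in $W$ dominating it. On $\Gamma$ we have $\xi\cdot\Gamma\geq-sH\cdot\Gamma$ and $\mu_{\max}(\pi^*\Omega_X)\leq(n-1)sH\cdot\Gamma$. Since $\Omega_{W/X}\subset\pi^*\Omega_X(-\xi)$, we get $\mu_{\max}(\Omega_W|_\Gamma)\leq nsH\cdot\Gamma$.

Some section of $k\xi+JH$ has multiplicity $b<k/(8n)$ along the image of $\Gamma$. Its leading term is a non-zero section of $S^b\Omega_W(k\xi+JH)|_\Gamma$. Therefore $\xi\cdot\Gamma\geq-(J/k+s/8)H\cdot\Gamma$. As $\Gamma$ was arbitrary, $s\leq J/k+s/8$.
\end{proof}

\noindent The first part of the next lemma is a form of the Le Potier--Simpson estimate.

\begin{lem}\label{upper-lem}
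\begin{enumerate}
\item Every subsheaf $V'$ of a tensor bundle satisfies $h^0(V'(J))\leq\rk V'\cdot P(J)$.
\item If $\Theta(k,J)$ contains a prime divisor, then
\[ h^0(S^k\Omega_X(J))\leq R_k\Big(P(J)-c\min\{1,\lambda k/J\}\,H^n\tbinom{J+n-1}{n}\Big). \]
\end{enumerate}
\end{lem}

\begin{proof}
Let $V'$ be a subsheaf of a tensor bundle $V$. For a general flag, $V'|_{X_i}$ is a subsheaf of $V|_{X_i}$ for all $i$. The restriction sequences give
\begin{equation}\label{tele-eq}
h^0(V'(J))\leq\sum_{i=0}^J\tbinom{J-i+n-2}{n-2}\,h^0(X_1,V'(i)).
\end{equation}
By semistability, $h^0(X_1,V'(i))\leq\rk V'\cdot(iH^n+1)$. This proves (1).

For (2), let $N\subset\Theta(k,J)$ be a prime divisor, $V=S^k\Omega_X$ and $b=\lceil k/(8n)\rceil$. There is a subvariety $\Sigma\subset W$, generically finite over $N$, along which all sections have multiplicity at least $b$. Let $V'\subset V$ be the sheaf of local sections with this property. Then $V(-bN)\subset V'$ and $H^0(V'(J))=H^0(V(J))$.

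Near a general point of $\Sigma$, write $N=\{x_1=0\}$ and $\Sigma=\{x_1=0,\ y=\phi(x)\}$, with affine fibre coordinates $y\in\mathbb C^{n-1}$. The local sections $x_1^i(y-\phi)^\beta$ with $i+|\beta|<b$ are independent modulo $\mathcal I_\Sigma^b$. So $V/V'$ has length at least $\binom{b+n-1}{n}\geq cbR_k$ at the generic point of $N$.

Put $e=bN\cdot H^{n-1}\geq b\lambda H^n$. The Harder--Narasimhan slopes of $V'|_{X_1}$ lie in $[-e,0]$, and their average is at most $-ce$. By convexity of $\mu\mapsto\max\{iH^n+\mu,0\}$, for $0\leq i\leq J$,
\begin{align*}
h^0(X_1,V'(i))&\leq R_k\big(iH^n-c\min\{iH^n,e\}+1\big)\\
&\leq R_k\big(iH^n(1-c\min\{1,b\lambda/J\})+1\big).
\end{align*}
Inserting this in \eqref{tele-eq} gives (2).
\end{proof}

\begin{lem}\label{lower-lem}
Suppose that $\Omega_X\langle sH\rangle$ is ample on the surface $X_2$. As $k\to\infty$ with $J\geq sk/8$ and $J/k$ bounded, we have uniformly
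\[ h^0(S^k\Omega_X(J))\geq R_kH^n\frac{J^n}{n!}\Big(1-C\delta\frac{k^2}{J^2}-o(1)\Big). \]
\end{lem}

\begin{proof}
Put $V=S^k\Omega_X$ and $\chi_1=h^0-h^1$. For $q\geq3$ the restriction sequence gives
\[ \chi_1(X_q,V(i))-\chi_1(X_q,V(i-1))\geq\chi_1(X_{q-1},V(i)). \]
Moreover $\chi_1(X_q,V(i))=0$ for $i\ll0$ and $q\geq2$. Hence
\begin{equation}\label{chi-eq}
h^0(V(J))\geq\sum_{i\leq J}\tbinom{J-i+n-3}{n-3}\,\chi_1(X_2,V(i)).
\end{equation}

Since $T_X\cong\Omega_X^{n-1}$, the twist $T_X\langle(n-1)sH\rangle$ is ample on $X_2$. By Serre duality and Kodaira vanishing on the corresponding projective bundle, $\chi_1(X_2,V(i))=0$ for $i\leq-nsk$ once $k$ is large.

Now let $|i|=O(k)$, and write $i_\pm=\max\{\pm i,0\}$. We have $\mathrm{ch}_2(V)=-R_k\frac{k(k+n)}{n(n+1)}c_2(X)$. So Riemann--Roch gives
\[ \chi(X_2,V(i))\geq R_kH^n(i^2/2-\delta k^2)-O(R_kk). \]
Serre duality and restriction to $X_1$ give $h^2(X_2,V(i))\leq R_kH^ni_-^2/2+O(R_kk)$. Thus
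\[ \chi_1(X_2,V(i))\geq R_kH^n(i_+^2/2-\delta k^2)-O(R_kk). \]
Sum over $-nsk<i\leq J$ in \eqref{chi-eq}, and use $J+nsk\leq(8n+1)J$.
\end{proof}

\begin{prop}\label{sigma-prop}
There is a constant $C_0=C_0(n)$ such that $\eta:=C_0(\sqrt\delta+\delta/\lambda)$ has the following properties.
\begin{enumerate}
\item $\sigma(H)\leq\eta$.
\item If $k$ is large, $J\geq\eta k$ and $J/k$ is bounded, then $h^0(S^k\Omega_X(J))\geq\frac12R_kH^nJ^n/n!$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $X_2$ very general, so that it meets each of the countably many sets $\Theta(k,J)$ properly. Let $s\geq\eta$ be a rational number such that $\Omega_X\langle sH\rangle$ is ample on $X_2$. Take $k$ large and divisible, and $J=sk/8$.

If $\Theta(k,J)$ contained a divisor, Lemmas~\ref{upper-lem} and \ref{lower-lem} would give $\min\{1,\lambda/s\}\leq C\delta/s^2$. This is impossible if $C_0$ is large. So $\Theta(k,J)$ has codimension at least two and meets $X_2$ in a finite set. By Lemma~\ref{curve-lem}, $\sigma(H)\leq s/4$ and $\Omega_X\langle\frac s2H\rangle$ is ample on $X_2$.

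Start with a large $s$ and halve it repeatedly until $s\in[\eta,2\eta)$. For this value the argument gives (1), and Lemma~\ref{lower-lem} gives (2).
\end{proof}

\subsection{$\delta\leq C$ if $\lambda\geq C$}\label{upper-ssec}
We prove Theorem~\ref{gen-thm}(2). Let $\alpha^n=1$ and $\lambda(\alpha)\geq1$. By Corollary~\ref{width-cor} and \eqref{AI-eq}, the Seshadri constant $\epsilon:=\epsilon_n(H)$ satisfies $\epsilon\geq c(H^n)^{1/n}$.

Let $\cW_k\subset S^k\Omega_X(m)$ be the saturation of the sheaf of leading forms of order $k$ of sections of $mH$. Then $\sum_k\rk\cW_k=h^0(mH)$. For large $m$ and $k\leq\epsilon m/2$ we have $\cW_k=S^k\Omega_X(m)$.

Fix an integer $t\geq1$ and put $J=(t+1)m$. Filter $H^0(X\times X,mH\boxtimes tmH)$ by the order of vanishing along the diagonal. The graded pieces inject into $H^0(\cW_k(tm))$. By Lemma~\ref{upper-lem}(1) the numbers $e_k=\rk\cW_k\cdot P(J)-h^0(\cW_k(tm))$ are non-negative. Their sum satisfies
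\[ \sum_ke_k\leq h^0(mH)\big(P(J)-h^0(tmH)\big)\leq\big(n/t+o(1)\big)\,h^0(mH)\,P(J). \]
The ranks $R_k$ with $\epsilon m/4\leq k\leq\epsilon m/2$ add up to at least $c\,h^0(mH)$. So for some $k$ in this range
\[ h^0(S^k\Omega_X(J))\geq R_kP(J)(1-C/t). \]

If $\Theta(k,J)$ contains a divisor, Lemma~\ref{upper-lem}(2) gives $\min\{1,\lambda(H)\epsilon/t\}\leq C/t$. Fix $t=t(n)$ so large that the right hand side is less than $1$. Then $\lambda(H)\epsilon\leq C$, and hence $\lambda(\alpha)\leq C$.

So if $\lambda(\alpha)$ exceeds this constant, $\Theta(k,J)$ has codimension at least two. By Lemma~\ref{curve-lem}, $\Omega_X\langle\frac{8(t+1)}\epsilon H\rangle$ is then nef on a general $X_2$. By \eqref{segre-eq}, $\delta(H)\leq C/\epsilon^2$, that is, $\delta(\alpha)\leq C$. \hfill$\Box$

\section{Proof of $\delta(\alpha)\geq c(n,\lambda_0)$}\label{gap-sec}

\noindent Let $\alpha^n=1$ and $\lambda(\alpha)\geq\lambda_0$. In this section the constants $c$ and $C$ may also depend on $\lambda_0$.

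\noindent For $r=1,2$ put $Y_r=X^r$, $\alpha_r=\sum\mathrm{pr}_i^*\alpha$ and $Z_r=\mathbb P(\Omega_{Y_r})$. So $Z_1=W$ and $\dim Z_r=2rn-1$. A point of $Z_2$ is a line $[v_1:v_2]$, where $v_1$ and $v_2$ are tangent vectors at two points of $X$. The group $\mathbb G_m$ acts on $Z_2$ by scaling $v_2$. The open set $Z_2^\circ=\{v_1\neq0,\ v_2\neq0\}$ is a $\mathbb G_m$-torsor over $W\times W$.

\noindent Every line bundle on $Z_r$ has the form $u\xi+\sum\mathrm{pr}_i^*N_i$. We call $(N_i)$ its \emph{base part}, and say that the base part is pseudoeffective if each $N_i$ is. The following lemma is where the holonomy enters.

\begin{lem}\label{hol-lem}
Let $\cN$ be a subsheaf of $\Omega_{Z_r}$. Then the base part of $-c_1(\cN)$ is pseudoeffective. Suppose that it is zero, that $\cN$ is saturated, and that the annihilator $\cF\subset T_{Z_r}$ of $\cN$ is non-zero. Then at a general point $\cF$ contains the tangent space to the fibre of $\pi$ if $r=1$, and the tangent line to the $\mathbb G_m$-orbit if $r=2$.
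\end{lem}

\begin{proof}
Write $Y=Y_r$, $Z=Z_r$ and $G=SL(n,\mathbb C)^r$. Let $\mathcal E$ be a tensor product of exterior powers of $\pi^*T_Y$, $T_{Z/Y}$ and their duals. Then $\pi_*\mathcal E(u\xi)$ is a sum of exterior tensor products of tensor bundles. Restricting to the factors of $Y$ and using \eqref{CP-eq}, we obtain:
\begin{itemize}
\item[($*$)] If $\mathcal E\otimes M$ has a non-zero section, the base part of the line bundle $M$ is pseudoeffective. If that base part is zero, the section is parallel, and hence $G$-invariant on every fibre of $\pi$.
\end{itemize}
The exterior powers of $\Omega_Z$ are filtered by such bundles $\mathcal E$. This proves the first assertion.

Under the further assumptions $c_1(\cF)$ has base part zero, because $K_Z=-rn\xi$. Put $\cF''=\cF\cap T_{Z/Y}$ and $\cF'=\cF/\cF''\subset\pi^*T_Y$. By ($*$), $-c_1(\cF')$ and $-c_1(\cF'')$ have pseudoeffective base parts. These add up to zero, so both vanish. Hence at a general point $z$ the subspaces $\cF'_z$ and $\cF''_z$ are invariant under the stabilizer of $z$ in $G$.

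Suppose $\cF''\neq0$. If $r=1$, the stabilizer acts irreducibly on $T_{Z/Y,z}$, and we are done. Let $r=2$ and $z=[v_1:v_2]$. The stabilizer contains the transvections $w\mapsto w+\phi(w)v_i$ of the $i$-th factor, for linear forms $\phi$ with $\phi(v_i)=0$. So an invariant subspace of $T_Y$ either lies in $\mathbb Cv_1\oplus\mathbb Cv_2$ or contains $v_1$ or $v_2$. Apply this to the preimage of $\cF''_z$ under $T_Y\to T_Y/\mathbb C(v_1+v_2)$. In each case $\cF''_z$ contains the image of $v_2$, which is tangent to the orbit.

It remains to exclude $\cF''=0$. In that case $\cF\cong\cF'$. Let $\overline\cF$ be the saturation of $\cF'$ in $\pi^*T_Y$. The class $c_1(\overline\cF)-c_1(\cF')$ is effective, and by ($*$) both its base part and the negative of its base part are pseudoeffective. So it equals $u\xi$ for some $u\geq0$. Now $H^0(Y,S^u\Omega_Y)=0$ for $u>0$, as there are no $G$-invariants. Hence $\cF'=\overline\cF$ in codimension one, and everywhere by reflexivity.

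By the transvection argument, $\cF'_z$ contains a non-zero vector $\sum a_iv_i$ with $a_i\in\mathbb C$. Say $a_1\neq0$. The group $G$ has a dense orbit on each fibre of $\pi$, and $\cF'$ is parallel. So the map $\cO(-\xi)\to\pi^*T_Y$, $v\mapsto\sum a_iv_i$, lands in $\cF'$, and therefore lifts to $T_Z$. If $r=2$, restrict this lift to the copy $\{v_2=0\}$ of $W$ over $X\times\{x\}$, and compose with the differential of the projection $Z\dashrightarrow W$. In both cases the tautological map $\cO(-\xi)\to\pi^*T_X$ lifts to $T_W$.

Local lifts are given by the geodesic sprays of local torsion-free holomorphic connections. So the obstruction to a global lift is the image of the Atiyah class under
\[ H^1(X,S^2\Omega_X\otimes T_X)\to H^1(X,\pi_*T_{W/X}(\xi))=H^1\big(X,(S^2\Omega_X\otimes T_X)/\Omega_X\big). \]
The summand $\Omega_X$ splits off by the trace, and the corresponding component of the Atiyah class is a multiple of $c_1(X)=0$. Hence the Atiyah class vanishes. Then $c_2(X)$ is numerically trivial, which contradicts $\delta>0$.
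\end{proof}

\noindent Let $b\geq1$ be a large integer, to be fixed in terms of $n$ and $\lambda_0$. Choose $a\in(0,1]$ such that $a\alpha$ is rational and $\frac12\leq a^nb^{n-1}\leq1$. Let $\eta=C_0(\sqrt{\delta(\alpha)}+\delta(\alpha)/\lambda(\alpha))$ be the number of Proposition~\ref{sigma-prop}, rescaled from $H$ to $\alpha$. We shall derive a contradiction from the assumption
\begin{equation}\label{small-eq}
2n\eta b\leq a.
\end{equation}
This shows $\eta\geq c$ and hence $\delta(\alpha)\geq c$, which is Theorem~\ref{gen-thm}(1).

\noindent Put
\[ L_1=3a\alpha+2b\xi\ \text{ on }W,\qquad L_2=a\alpha_2+b\xi\ \text{ on }Z_2. \]
By Proposition~\ref{sigma-prop}(2) and \eqref{small-eq}, $a\alpha+t\xi$ is big on $W$ for $0<t\leq2b$. For divisible $m$ we have
\begin{equation}\label{split-eq}
H^0(Z_2,mL_2)=\bigoplus_{k=0}^{bm}H^0(W,am\alpha+k\xi)\otimes H^0(W,am\alpha+(bm-k)\xi).
\end{equation}
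Apply Lemma~\ref{upper-lem}(1) to all summands, and Proposition~\ref{sigma-prop}(2) to those with $bm/3\leq k\leq2bm/3$. For large $m$ this gives
\begin{equation}\label{vol-eq}
\vol(L_1)\leq C,\qquad cb\,m^{4n-1}\leq h^0(Z_2,mL_2)\leq Cb\,m^{4n-1}.
\end{equation}
We also record a consequence of the bigness just noted. Let $E_w$ be the exceptional divisor over a very general point $w\in W$, and let $0\leq t\leq b$. Adding the big class $a\alpha+(2b-t)\xi$ shows:
\begin{equation}\label{thr-eq}
2a\alpha+t\xi-\tau E_w\text{ pseudoeffective}\quad\Longrightarrow\quad\tau\leq\epsilon_1(L_1).
\end{equation}

\begin{lem}\label{widths-lem}
We have $\epsilon_1(L_1)\leq C$ and $\epsilon_1(L_2)\leq Cb^{1/(4n-1)}$.
\end{lem}

\begin{proof}
On $Z_r$ consider the curve class $\Gamma=\xi^{rn-1}\cdot\pi^*\alpha_r^{rn-1}$. It is movable, because $\Omega_{Y_r}$ is semistable of degree zero on a general complete intersection curve, so that $\xi$ is nef over such a curve. We have $\xi\cdot\Gamma=0$ and $\pi^*N\cdot\Gamma=N\cdot\alpha_r^{rn-1}$. By Lemma~\ref{hol-lem}, all subsheaves of $\Omega_{Z_r}$ have $\Gamma$-degree $\leq0$.

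Suppose that $\epsilon_1(L_r)$ exceeds a large constant times $\max\{1,\vol(L_r)^{1/\dim Z_r}\}$. Then Proposition~\ref{fib-prop} applies. The base part $(N_i)$ of $-c_1(\cN)$ satisfies
\[ \sum N_i\cdot\alpha^{n-1}\leq Ca/\epsilon_1(L_r)<\lambda_0, \]
so it is zero. By Lemma~\ref{hol-lem} and Proposition~\ref{fib-prop}(2), some section of a multiple $mL_r$ has multiplicity at least $m\tau$, where $\tau=\epsilon_1(L_r)/4$. This holds along a very general fibre of $\pi$ if $r=1$, and along a very general $\mathbb G_m$-orbit if $r=2$.

Let $r=1$. We obtain a section of $S^{2bm}\Omega_X(3am\alpha)$ vanishing to order at least $m\tau$ at a very general point $x\in X$. Apply Lemma~\ref{scalar-lem} to the blow-up of $x$, with exceptional divisor $E_x$. Since $\sigma(\alpha)\leq\eta$, inequality \eqref{small-eq} shows that $4a\alpha-\tau E_x$ is pseudoeffective. By Corollary~\ref{width-cor}, $\tau\leq4a\,\epsilon_1(\alpha)\leq C$. Together with \eqref{vol-eq} this proves the first bound.

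Let $r=2$. Each component of the section in \eqref{split-eq} has multiplicity at least $m\tau$ along the orbit, and hence at a very general point $(w_1,w_2)\in W\times W$. The multiplicity of a non-zero element of a tensor product of two spaces of sections is at most the sum of the maximal multiplicities in the two factors. So \eqref{thr-eq} gives $\tau\leq2\epsilon_1(L_1)\leq C$. Together with \eqref{vol-eq} this proves the second bound.
\end{proof}

\noindent \textit{Proof of Theorem~\ref{gen-thm}(1).} Let $m$ be large and divisible. Put $U=H^0(Z_2,mL_2)$ and $h=\dim U$.

\smallskip
\noindent\emph{Vanishing along the diagonal.} Let $\mathsf D\subset Z_2^\circ$ be the copy of $W$ consisting of the points $[v:v]$ over the diagonal of $X\times X$. Its conormal bundle is an extension of $\pi^*\Omega_X(-\xi)$ by $\pi^*\Omega_X$, and $L_2|_{\mathsf D}=2a\alpha+b\xi$. So the sections vanishing to order at least $\tau m$ along $\mathsf D$ have codimension at most
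\[ \sum_{i+j<\tau m}h^0\big(X,S^i\Omega_X\otimes S^j\Omega_X\otimes S^{bm-j}\Omega_X(2am\alpha)\big) \]
in $U$. By Lemma~\ref{upper-lem}(1) this sum is at most
\[ C(\tau m)^{2n}(bm)^{n-1}(am)^n\leq C\tau^{2n}m^{4n-1}. \]
By \eqref{vol-eq} it is at most $h/2$ for $\tau=cb^{1/(2n)}$ with $c$ small. Hence $U$ has a basis $s_1,\dots,s_h$ with
\begin{equation}\label{ord-eq}
\sum_j\ord_{\mathsf D}s_j\geq c\,hm\,b^{1/(2n)}.
\end{equation}

\smallskip
\noindent\emph{The Wronskian.} Filter $U$ by the order of vanishing at a general point of $Z_2$. Let $h_k$ be the dimension of the $k$-th graded piece, and put
\[ K=\sum kh_k\leq hm\,\epsilon_1(L_2). \]
In local coordinates consider the determinants $\det(\partial^{\beta_i}s_j)$ in which exactly $h_k$ of the multi-indices $\beta_i$ have order $k$. They do not all vanish. For every $k$, a determinant with more than $h_0+\dots+h_k$ rows of order $\leq k$ vanishes identically. So the determinants considered are the components of a non-zero global section
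\[ \mathsf w\in H^0\Big(Z_2,\ \bigotimes_k\textstyle\bigwedge^{h_k}S^k\Omega_{Z_2}\otimes\cO(hmL_2)\Big)\subset H^0\big(Z_2,\Omega_{Z_2}^{\otimes K}(hmL_2)\big). \]
Up to a scalar, $\mathsf w$ does not depend on the basis. By \eqref{ord-eq}, its multiplicity along $\mathsf D$ is at least $hm\rho$, where
\begin{equation}\label{rho-eq}
\rho:=cb^{1/(2n)}-\epsilon_1(L_2).
\end{equation}

\smallskip
\noindent\emph{Descent to $W$.} The $\mathbb G_m$-equivariant bundle $\Omega_{Z_2^\circ}$ descends to a bundle $\mathcal A$ on $W\times W$, which is an extension of $\cO$ by $\Omega_{W\times W}$. Compute $\mathsf w$ in a basis adapted to \eqref{split-eq}. We see that it is an eigenvector for $\mathbb G_m$ and descends to a section of
\[ \mathcal A^{\otimes K}\otimes\big(\cO(hma\,\alpha+j_1\xi)\boxtimes\cO(hma\,\alpha+j_2\xi)\big),\qquad j_1,j_2\geq0,\quad j_1+j_2=hmb. \]
The subvariety $\mathsf D$ maps onto the diagonal of $W\times W$. So this section has multiplicity at least $hm\rho$ along that diagonal.

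Restrict it to $W\times\{w\}$ for a very general point $w$. There $\mathcal A$ is filtered by trivial bundles, $\pi^*\Omega_X$ and $\Omega_{W/X}\subset\pi^*\Omega_X(-\xi)$. Pass to the top graded piece of $\mathcal A^{\otimes K}$ in which the section is non-zero. We obtain a non-zero section of
\[ \pi^*\Omega_X^{\otimes k}(hma\,\alpha+j\xi),\qquad k\leq K,\quad0\leq j\leq hmb, \]
with multiplicity at least $hm\rho$ at $w$.

For large $b$, Lemma~\ref{widths-lem} gives $\rho>0$ and $K\leq2hmb$. So $kn\sigma(\alpha)\leq hma$ by \eqref{small-eq}. Lemma~\ref{scalar-lem}, applied to the blow-up of $W$ at $w$, shows that $2a\alpha+\frac j{hm}\xi-\rho E_w$ is pseudoeffective. By \eqref{thr-eq}, \eqref{rho-eq} and Lemma~\ref{widths-lem},
\[ cb^{1/(2n)}\leq\epsilon_1(L_1)+\epsilon_1(L_2)\leq Cb^{1/(4n-1)}. \]
The constants do not depend on $b$. So this is false once $b$ is large in terms of $n$ and $\lambda_0$, and for such $b$ the assumption \eqref{small-eq} fails. \hfill$\Box$

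\section{Numerical dimension, abundance and boundedness}\label{appl-sec}

\noindent To pass from Theorem~\ref{gen-thm} to Theorem~\ref{main-thm} we use two results of Birkar \cite{Bir23}. Let $X'$ be a projective $n$-fold with canonical singularities and $K_{X'}\sim0$, and let $N'$ be an ample $\mathbb Q$-Cartier Weil divisor on $X'$.
\begin{itemize}
\item[(i)] There is $m_0=m_0(n)$ such that $|m_0N'|$ defines a birational map.
\item[(ii)] If $N'$ is a prime divisor of volume at most $v$, the pairs $(X',N')$ are bounded. That is, there is a very ample $H'$ with $H'^n$ and $N'\cdot H'^{n-1}$ bounded in terms of $n$ and $v$.
\end{itemize}

\noindent \textit{Proof of Theorem~\ref{main-thm}.} By continuity and homogeneity we may assume that $\alpha$ is a multiple of a very ample class and that $\alpha^n=1$.

Let $N$ be a numerically non-trivial pseudoeffective Cartier divisor. It is big by (B), and by \cite{BCHM10} it has an ample model $X'$. This model has canonical singularities and trivial canonical class. By (i), $m_0N$ is effective and $\vol(N)\geq m_0^{-n}$. The Khovanskii--Teissier inequality and Fujita approximation give
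\begin{equation}\label{KT-eq}
N\cdot\alpha^{n-1}\geq\vol(N)^{1/n}\geq1/m_0.
\end{equation}
So $\lambda(\alpha)\geq1/m_0$, and the lower bound follows from Theorem~\ref{gen-thm}(1).

For the upper bound, Theorem~\ref{gen-thm}(2) lets us assume that $N\cdot\alpha^{n-1}\leq C$ for some such $N$. Replace $N$ by a prime component of a member of $|m_0N|$. It is again big, and its volume is bounded by \eqref{KT-eq}. The map $X\dashrightarrow X'$ to its ample model contracts no divisor, since a contracted divisor would not be big.

Let $N'$ be the transform of $N$, and take $H'$ as in (ii). By the Khovanskii--Teissier inequalities $N'^{n-1}\cdot H'$ is bounded, and $N'^n\geq m_0^{-n}$. So Siu's criterion \cite[Thm.2.2.15]{Laz04} shows that $CN'-H'$ is big. Hence the transform $M$ of $H'$ on $X$ satisfies $0\leq M\cdot\alpha^{n-1}\leq C$.

Since $H'$ is very ample, $\Omega_X(2M)$ is globally generated outside a set of codimension two. It is therefore nef on a general complete intersection surface. By \eqref{segre-eq} and the Hodge index theorem,
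\[ c_2(X)\cdot\alpha^{n-2}\leq C\,M^2\cdot\alpha^{n-2}\leq C\,(M\cdot\alpha^{n-1})^2\leq C. \]
This proves the upper bound. \hfill$\Box$

\begin{cor}\label{nd-cor}
If $X$ satisfies \textup{(B)}, every nef $\mathbb R$-divisor on $X$ has numerical dimension $0$, $n/2$ or $n$. If moreover $n$ is odd, every nef $\mathbb R$-divisor is semi-ample.
\end{cor}

\begin{proof}
Let $D$ be nef and $A$ ample. The polynomial $(D+tA)^n$ vanishes to order $e=n-\nu(D)$ at $t=0$. By Theorem~\ref{main-thm}, the polynomial $c_2(X)\cdot(D+tA)^{n-2}$ vanishes to order $e-2e/n$. So $2e/n$ is an integer, which proves the first claim.

If $n$ is odd, every non-zero nef class is therefore big. Inside the big cone the nef cone is locally rational polyhedral \cite{Kaw88}. By compactness it is spanned by finitely many nef and big Cartier divisors. These are semi-ample by the base point free theorem.
\end{proof}

\noindent On threefolds the theorem also applies to classes that are not nef, which is where the numerical dimensions of \cite{Eck16} can differ. It shows that the growth of the volume, which defines $\nu_{\mathrm{Vol}}$, is governed by the second Chern classes of the minimal models.

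\begin{cor}
Let $X$ be a Calabi--Yau threefold satisfying \textup{(B)}, let $D$ be a pseudoeffective $\mathbb R$-divisor and let $A$ be ample. For $t>0$ let $X_t$ be a minimal model on which the transform $D_t$ of $D+tA$ is nef. Then
\[ C_3^{-3}\,\big(c_2(X_t)\cdot D_t\big)^3\leq\vol(D+tA)\leq C_3^{3}\,\big(c_2(X_t)\cdot D_t\big)^3. \]
If $D$ is neither big nor numerically trivial, then $D$ is nef on no minimal model of $X$.
\end{cor}

\begin{proof}
The model $X_t$ exists by \cite{BCHM10}, and by (B) it is reached by flops. All minimal models of $X$ are smooth by \cite{Kol89}, so they are Calabi--Yau threefolds satisfying (B). Apply Theorem~\ref{main-thm} and Corollary~\ref{nd-cor} to them.
\end{proof}

\begin{cor}\label{bdd-cor}
Fix $n$ and $M$. The Calabi--Yau $n$-folds that satisfy \textup{(B)} and carry an ample Cartier divisor $H$ with $c_2(X)\cdot H^{n-2}\leq M$ form finitely many deformation families.
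\end{cor}

\begin{proof}
By Theorem~\ref{main-thm} we have $H^n\leq(C_nM)^{n/(n-2)}$. Polarized manifolds with bounded $H^n$ and $K_X\cdot H^{n-1}=0$ form a bounded family by the theorem of Koll\'ar and Matsusaka \cite{KM83}.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[AI20]{AI20} F.~Ambro, A.~Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020); arXiv:1901.09341.

\bibitem[Bea83]{Bea83} A.~Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983).

\bibitem[Bir23]{Bir23} C.~Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES \textbf{137} (2023).

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u aun, Th.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

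\bibitem[CP19]{CP19} F.~Campana, M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019).

\bibitem[CP26]{CP26} J.~Cao, M.~P\u aun, \emph{Jet estimates and canonical non-vanishing -- a survey}, arXiv:2612.21064.

\bibitem[Eck16]{Eck16} T.~Eckl, \emph{Numerical analogues of the Kodaira dimension and the Abundance Conjecture}, Manuscripta Math. \textbf{150} (2016); arXiv:1505.01262.

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle, R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem[Fuj87]{Fuj87} A.~Fujiki, \emph{On the de Rham cohomology group of a compact K\"ahler symplectic manifold}, Adv. Stud. Pure Math. \textbf{10} (1987).

\bibitem[GKP16]{GKP16} D.~Greb, S.~Kebekus, Th.~Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).

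\bibitem[HK03]{HK03} J.-M.~Hwang, J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003).

\bibitem[JN21]{JN21} W.~Jiang, A.~Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. \textbf{193} (2021).

\bibitem[KW14]{KW14} A.~Kanazawa, P.~M.~H.~Wilson, \emph{Trilinear forms and Chern classes of Calabi--Yau threefolds}, Osaka J. Math. \textbf{51} (2014).

\bibitem[Kaw88]{Kaw88} Y.~Kawamata, \emph{Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces}, Ann. of Math. \textbf{127} (1988).

\bibitem[Kol89]{Kol89} J.~Koll\'ar, \emph{Flops}, Nagoya Math. J. \textbf{113} (1989).

\bibitem[KM83]{KM83} J.~Koll\'ar, T.~Matsusaka, \emph{Riemann--Roch type inequalities}, Amer. J. Math. \textbf{105} (1983).

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

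\bibitem[Leh13]{Leh13} B.~Lehmann, \emph{Comparing numerical dimensions}, Algebra Number Theory \textbf{7} (2013).

\bibitem[Les22]{Les22} J.~Lesieutre, \emph{Notions of numerical Iitaka dimension do not coincide}, J. Algebraic Geom. \textbf{31} (2022).

\bibitem[MR82]{MR82} V.~Mehta, A.~Ramanathan, \emph{Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. \textbf{258} (1982).

\bibitem[Nak05]{Nak05} M.~Nakamaye, \emph{Seshadri constants at very general points}, Trans. Amer. Math. Soc. \textbf{357} (2005).

\bibitem[Ope26a]{Ope26a} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 24 September 2026.

\bibitem[Ope26b]{Ope26b} OpenAI, \emph{Numerical semiampleness of nef adjoint divisors}, preprint, 3 October 2026.

\bibitem[SBW94]{SBW94} N.~Shepherd-Barron, P.~M.~H.~Wilson, \emph{Singular threefolds with numerically trivial first and second Chern classes}, J. Algebraic Geom. \textbf{3} (1994).

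\bibitem[Wil21]{Wil21} P.~M.~H.~Wilson, \emph{Boundedness questions for Calabi--Yau threefolds}, J. Algebraic Geom. \textbf{30} (2021).

\bibitem[Yau78]{Yau78} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. \textbf{31} (1978).

\end{thebibliography}

\end{document}
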